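\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{df}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\newline\noindent}

\begin{document}
\title{Universal coverings of projective threefolds with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a projective threefold $X$ whose universal covering contains no compact curve
and has no plurisubharmonic exhaustion function. No compact K\"ahler threefold homotopy
equivalent to $X$ has a Stein universal covering. For every $n\geq 5$ we construct a projective
$n$-fold whose universal covering contains no compact curve and does not have the homotopy type of
an $n$-dimensional Stein manifold.
\end{abstract}

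\section{Introduction}

Let $X$ be a projective manifold and $p:\tilde X\to X$ its universal covering. One says that $X$ has
large fundamental group if $\tilde X$ contains no compact analytic subset of positive dimension. In this
case the Shafarevich conjecture predicts that $\tilde X$ is Stein (see \cite{Ko}), and this is true when
$\pi_1(X)$ is linear \cite{EKPR}. We ask how much convexity the absence of compact curves gives in general.

For coverings of 1-convex surfaces the obstructions to convexity come from infinite Nori strings of
compact curves. Such a string prevents weak 1-completeness \cite{Co}. Col\c toiu and Joi\c ta showed that
the discrete disk property holds if there is no string of rational curves \cite{CJ1}, and that it may fail
otherwise \cite{CJ2}. An infinite Nori string in the universal covering of a projective surface was recently
found in \cite{OA1}. Then \cite{OA2} gave a projective fourfold with large fundamental group whose universal
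covering is not Stein, because it contains a Cousin group. However a Cousin group is weakly 1-complete, and
this fourfold can be deformed to one whose universal covering is Stein (Remark 2). So it remained unknown
whether there is an example of smaller dimension, whether a plurisubharmonic exhaustion always exists, and
whether the topology of $X$ can force $\tilde X$ to be non-Stein.

In this paper we answer these three questions. Our main result is the following (see Theorems \ref{main} and
\ref{homot}): \textit{There is a projective threefold $X$ with large fundamental group such that $\tilde X$
is not weakly 1-complete, and such that no compact K\"ahler threefold homotopy equivalent to $X$ has a Stein
universal covering.} The threefold has negative holomorphic bisectional curvature, so $\tilde X$ does satisfy
the discrete disk property. In higher dimension the topology of $\tilde X$ alone is an obstruction
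(Theorem \ref{top}): \textit{For every $n\geq 5$ there is a projective $n$-fold with large fundamental group
whose universal covering has non-zero homology in a degree greater than $n$.}

We start from the examples of \cite{OA1} and \cite{OA2}, which we use only through Theorems \ref{string} and
\ref{cousin} below. The idea of obtaining a large fundamental group by taking a complete intersection in a
product with an abelian variety is from \cite{OA2}. There the complete intersection has to contain a given
abelian surface, which forces dimension four. We blow up first, so that branched coverings of that surface
appear as exceptional divisors of a general complete intersection. We then chain these divisors along a Nori
string. This produces a string in which compact Levi-flat sets take the place of the compact curves.

It should be said that we do not settle the case of surfaces with large fundamental group. However our
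threefold has a generically finite map to an abelian variety, and in this class dimension three is the smallest
possible (Remark 1). For related results on linear coverings of surfaces see \cite{Liu}.

\section{Preliminaries}

Projective manifolds are assumed connected, and $\tilde M$ denotes the universal covering of $M$, except
for the coverings $\tilde A$, $\tilde D$ and the inverse images defined explicitly below. A plurisubharmonic
function is upper semicontinuous and is allowed to be identically $-\infty$. A complex manifold is weakly
1-complete if it has a continuous plurisubharmonic exhaustion function. We write
$\Delta_r=\{z\in\C:|z|<r\}$, $\Delta=\Delta_1$ and $d^c=i(\overline\partial-\partial)$.

\begin{df}[\cite{CJ1}]
A complex space $M$ satisfies the discrete disk property if the following holds. Whenever
$f_j:\Delta_{1+\epsilon}\to M$ are holomorphic maps which converge uniformly on the unit circle and send
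$\Delta_{1+\epsilon}\setminus\Delta$ into a fixed compact set, the sets $f_j(\overline\Delta)$ also lie in a
fixed compact set.
\end{df}

\begin{df}
An infinite Nori string is a connected non-compact complex curve whose irreducible components are all compact.
\end{df}

The next two results are the main theorems of \cite{OA1} and \cite{OA2} respectively.

\begin{teo}\label{string}
There exist a smooth projective surface $Y_0$ and a connected nodal curve $Z\subset Y_0$ with smooth rational
irreducible components such that the image of $\pi_1(Z)\to\pi_1(Y_0)$ is infinite.
\end{teo}

\begin{teo}\label{cousin}
There exist a projective manifold $S$ and a simple abelian surface $A\subset S$ such that the image of
$\pi_1(A)\to\pi_1(S)$ is infinite cyclic.
\end{teo}

We fix $Y_0$, $Z$, $S$ and $A$ from now on. The following theorem is due to Mohsen \cite{Mo}.

\begin{teo}\label{mohsen}
Let $V$ be a projective manifold with a K\"ahler metric and an ample line bundle $L$, and suppose that
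$\dim V\geq 4n$. For every large enough $m$ there are $\dim V-n$ sections of $L^m$ which vanish transversally
along an $n$-dimensional submanifold whose induced metric has negative holomorphic bisectional curvature.
\end{teo}

We also need the Andreotti--Frankel theorem for sheaves, see \cite{KS}, Theorem 10.3.8. Recall that a sheaf
is weakly $\C$-constructible if it is locally constant on the strata of a complex analytic stratification;
its stalks may be infinite dimensional. The higher direct images of such a sheaf under a proper holomorphic map
of manifolds are again weakly $\C$-constructible (\cite{KS}, Section 8.5).

\begin{prop}\label{vanish}
Let $\mathcal F$ be a weakly $\C$-constructible sheaf of vector spaces on a Stein manifold $M$, supported on an
analytic set of dimension at most $e$. Then $H^j(M,\mathcal F)=0$ for $j>e$.
\end{prop}

We now describe the covering of $A$ induced by $\tilde S$. Write $A=\C^2/G$. The map
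$\pi_1(A)\to\pi_1(S)$ gives a surjection $G\to\Z$. Let $K$ be its kernel and $h:\C^2\to\R$ its
$\R$-linear extension. Every connected component of the inverse image of $A$ in $\tilde S$ is isomorphic to
$\tilde A:=\C^2/K$. We identify $\tilde A$ with one of them.

The function $h$ is pluriharmonic and proper on $\tilde A$, and $T:=\{h=0\}\subset\tilde A$ is a real torus of
dimension 3. The closed forms $dh$, $d^ch$, $\lambda:=\partial h$ and
$$\theta:=dh\wedge d^ch=2i\lambda\wedge\overline\lambda\geq 0$$
descend to $A$. Let $\ell\subset\C^2$ be the complex line $\ker\lambda$, which is contained in $\ker h$.
The translates of the image of $\ell$ foliate $T$, and we call them leaves. The next lemma goes back to
Cousin \cite{Cou}.

\begin{lem}\label{basic}
a) $\int_\Gamma\theta>0$ for every curve $\Gamma\subset A$, and $\tilde A$ contains no compact curve.
\nn
b) Every leaf is dense in $T$.
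\end{lem}

\begin{proof}
The image of $\ell$ in $A$ is not compact, since $A$ contains no elliptic curve. An irreducible curve on which
$\lambda$ vanishes would be a translate of this image. Hence $\int_\Gamma\theta>0$. On a compact irreducible curve
of $\tilde A$ the function $h$ would be constant, so $\lambda$ would vanish on its projection to $A$. This
proves a). The closure of the image of $\ell$ in $T$ is a subtorus. It cannot have dimension 2, for then it
would be equal to this image. So it is $T$.
\end{proof}

\section{The Results}

The first lemma is a standard dimension count (compare \cite{KV} and \cite{OA2}).

\begin{lem}\label{finite}
Let $V$ be a projective manifold with a very ample line bundle $L$, and $U\subset V$ a locally closed algebraic
subset. Let $u:U\to Q$ be a morphism to a projective variety, with all fibers of dimension at most $c$. If
$m>\dim Q$, then for $(s_1,\dots,s_c)$ in a dense Zariski open subset of $H^0(V,L^m)^c$ the restriction of $u$
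to $U\cap\{s_1=\dots=s_c=0\}$ has finite fibers.
\end{lem}

\begin{proof}
By Chevalley's theorem the $c$-tuples with this property form a constructible set, so it is enough to see that
they are dense. This follows by induction from the following claim: if the fibers of $u$ have dimension at
most $e$, with $e\geq1$, then for a general $s$ the fibers of $u$ on $U\cap\{s=0\}$ have dimension at most $e-1$.

Let $I\subset Q\times H^0(V,L^m)$ be the constructible set of pairs $(y,s)$ such that
$u^{-1}(y)\cap\{s=0\}$ has dimension $e$. For such a pair, $s$ vanishes on an $e$-dimensional irreducible
component $F$ of $u^{-1}(y)$. Choose two sections of $L$ whose ratio is not constant on $F$. Their $m+1$
monomials of degree $m$ are linearly independent on $F$. Therefore each fiber of $I\to Q$ lies in a finite
union of linear subspaces of codimension at least $m+1$. It follows that $\dim I<\dim H^0(V,L^m)$, which proves
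the claim.
\end{proof}

\begin{lem}\label{cut}
Let $n\geq3$ and $k\geq1$. Let $Y$ be a projective manifold (possibly a point), $B$ an abelian variety of
dimension $b\geq 4n$, and $W=Y\times S^k\times B$. Let $\sigma:V\to W$ be a composition of blow-ups with smooth
centers whose exceptional divisors $E_1,\dots,E_s\subset V$ are smooth and connected. Put $c=\dim V-n$. Assume that
$\sigma(E_i)\subset Y\times A^k\times\{0\}$ and that all fibers of the induced maps $q_i:E_i\to A^k$ have dimension
at most $c$. Then, for every ample line bundle $L$ on $V$, there is an $n$-dimensional projective manifold
$X\subset V$, cut out transversally by $c$ sections of a power of $L$, such that:
\nn
a) $\pi_1(X)\to\pi_1(W)$ is an isomorphism;
\nn
b) $X$ meets $E_i$ transversally along a connected divisor $D_i$, and $q_i:D_i\to A^k$ is finite;
\nn
c) the projection $X\setminus\bigcup D_i\to B$ has finite fibers;
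\nn
d) $X$ has a K\"ahler metric with negative holomorphic bisectional curvature;
\nn
e) $X$ has large fundamental group.
\end{lem}

\begin{proof}
We may assume that $L$ is very ample. The fibers of $V\setminus\bigcup E_i\to B$ have dimension at most
$\dim V-b\leq c$. Take $m$ large. We apply Lemma \ref{finite} to this map and to the maps $q_i$, and the
theorems of Bertini and Lefschetz to $V$ and to the $E_i$. Since $\pi_1(V)=\pi_1(W)$, we get that a), b) and c)
hold for all $c$-tuples in a dense Zariski open subset of $H^0(V,L^m)^c$. By Theorem \ref{mohsen}, d) holds on a
non-empty set of $c$-tuples, open in the Euclidean topology. We choose a $c$-tuple in both sets.

By a) we have
\begin{equation}\label{fp}
\tilde X=X\times_W\tilde W,\qquad \tilde W=\tilde Y\times\tilde S^k\times\C^b .
\end{equation}
If e) fails then, $X$ being projective, $\tilde X$ contains a compact irreducible curve $F$. The projection of $F$
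to $\C^b$ is a point, so c) gives $p(F)\subset D_i$ for some $i$. The projection of $F$ to $\tilde S^k$ then lies in
a copy of $\tilde A^k$, and it is a point by Lemma \ref{basic}. Thus $q_i$ contracts the curve $p(F)$, which
contradicts b).
\end{proof}

The next lemma says that the level sets of $h$ on a branched covering of $\tilde A$ behave like compact curves.
We keep the notations $h$ and $\theta$ for the pull-backs.

\begin{lem}\label{levi}
Let $D$ be a smooth projective surface and $q:D\to A$ a finite map. Let $\tilde D=D\times_A\tilde A$, and let
$\Lambda'$ be a connected component of the compact set $\Lambda=\{h=0\}\subset\tilde D$. Then:
\nn
a) $\Lambda'$ contains a germ of a complex curve, and every plurisubharmonic function on a neighborhood of
$\Lambda'$ is constant on $\Lambda'$;
\nn
b) for every irreducible curve $\Gamma\subset D$, the set $\Lambda'$ meets the inverse image $\tilde\Gamma$ of
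$\Gamma$ in $\tilde D$.
\end{lem}

\begin{proof}
The set $\Lambda$ is real analytic, hence locally connected. So $\Lambda'$ is open and closed in $\Lambda$.

a) Let $\phi$ be plurisubharmonic near $\Lambda'$, and let $M$ be the non-empty compact set where
$\phi_{|\Lambda'}$ attains its maximum. Denote by $\tilde q:\tilde D\to\tilde A$ the projection and by $e(x)$ its
local degree at $x$. For $a\in T$ we put
$$\nu(a)=\sum_{x\in M,\ \tilde q(x)=a}e(x).$$
Fix $a\in T$ and let $x_1,\dots,x_r$ be the points of $\tilde q^{-1}(a)$. If $N$ is a small connected neighborhood
of $a$, then $\tilde q^{-1}(N)$ is a disjoint union of open sets $U_j\ni x_j$, with $U_j\to N$ proper of degree
$e(x_j)$. We may assume that $U_j\cap M=\emptyset$ if $x_j\notin M$, and that $U_j\cap\Lambda\subset\Lambda'$ if
$x_j\in M$. For $a'\in N\cap T$ we then have
\begin{equation}\label{nu}
\nu(a')\leq\nu(a),
\end{equation}
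with equality if and only if $\tilde q^{-1}(a')\cap U_j\subset M$ for all $j$ such that $x_j\in M$. In particular
$\nu$ is upper semicontinuous.

Let $\delta\subset N$ be a small disk centered at $a$ in the leaf through $a$, and suppose that $x_j\in M$. Each
irreducible component of the curve $\tilde q^{-1}(\delta)\cap U_j$ is mapped onto $\delta$, so it passes through $x_j$.
It lies in $\Lambda'$, so by the maximum principle it lies in $M$. Hence equality holds in (\ref{nu}) for
$a'\in\delta$, and $\nu$ is constant on every leaf.

The set where $\nu$ is maximal is therefore closed and contains a leaf. By Lemma \ref{basic}, $\nu$ is constant on $T$.
So equality always holds in (\ref{nu}), which shows that $M$ is open in $\Lambda'$. Thus $M=\Lambda'$. Along the way we
have also found germs of curves in $\Lambda'$.

b) Suppose that $\Lambda'\cap\tilde\Gamma=\emptyset$. Choose a relatively compact open neighborhood $U$ of $\Lambda'$
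such that $\overline U\cap\tilde\Gamma=\emptyset$ and $\partial U\cap\Lambda=\emptyset$. Choose a smooth function
$\chi\geq0$ on $\R$ with $\chi(0)>0$, whose support is so small that $\chi(h)$ vanishes near $\partial U$. The form
$\chi(h)\theta$ on $U$, extended by zero, is smooth and compactly supported in $\tilde D$. It is closed because
$dh\wedge\theta=0$. Summing its translates under the deck group we obtain a closed form $\theta'=f\theta$ on $D$,
where $f\geq0$ is not identically zero and vanishes on $\Gamma$.

The forms $\theta$ and $\theta'$ are semipositive and not identically zero, so their classes in $H^{1,1}(D,\R)$ are
not zero. Moreover $\theta\wedge\theta=\theta\wedge\theta'=\theta'\wedge\theta'=0$. By the Hodge index theorem the two
classes are proportional. This is impossible: $\int_\Gamma\theta'=0$, while $\int_\Gamma\theta>0$ by
Lemma \ref{basic}, since $q(\Gamma)$ is a curve.
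\end{proof}

\begin{teo}\label{main}
There exists a projective threefold $X$ with large fundamental group and with the following properties.
\nn
a) $\tilde X$ contains a closed, connected, non-compact set on which every plurisubharmonic function on $\tilde X$ is
constant. In particular $\tilde X$ is not weakly 1-complete.
\nn
b) $\tilde X$ contains a compact set with no Stein neighborhood. In particular $\tilde X$ is not an increasing union
of Stein open subsets.
\nn
c) $X$ has a K\"ahler metric with negative holomorphic bisectional curvature, and $\tilde X$ satisfies the discrete disk
property.
\nn
d) $X$ has a generically finite map to an abelian variety.
\end{teo}

\begin{proof}
\textbf{Step 1.} We construct the ambient manifold. Let $C_1,\dots,C_s$ be the irreducible components of $Z$ and let $B$
be an abelian variety of dimension 12. We set
$$W=Y_0\times S\times B,\qquad P_i=C_i\times A\times\{0\}\subset W.$$
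We blow up $P_1$, then the proper transform of $P_2$, and so on up to $P_s$. Let $\sigma:V\to W$ be the composition and
$E_1,\dots,E_s\subset V$ the exceptional divisors.

No point lies on three of the $P_i$. Near a point of $P_i\cap P_j$, with $i<j$, we choose coordinates $(x,y)$ on $Y_0$
such that $C_i=\{y=0\}$ and $C_j=\{x=0\}$. We choose coordinates $(a,w)$ on $S\times B$ such that
$A\times\{0\}=\{w=0\}$; here $a$ and $w$ are vectors. Then $P_i=\{y=w=0\}$ and $P_j=\{x=w=0\}$.

After blowing up $P_i$, the proper transform of $P_j$ lies in the chart $w=yw'$, where it is given by $x=w'=0$. So it is
smooth and transversal to the exceptional divisor $\{y=0\}$. After blowing it up we have, in the chart $w'=xw''$,
$$E_i=\{y=0\},\qquad E_j=\{x=0\}.$$
Therefore all centers are smooth, and every $E_i$ is smooth and connected. Also $E_i\cap E_j$ has a component of
codimension 2 in $V$ lying over each point of $C_i\cap C_j$.

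The coordinates $a$ take no part in these blow-ups, and the same is true near the points which lie on a single $P_i$.
Hence $q_i:E_i\to A$ is a submersion, and its fibers have dimension $\dim V-3$.

\textbf{Step 2.} We apply Lemma \ref{cut} with $n=3$, $k=1$ and $Y=Y_0$. We obtain a threefold $X\subset V$ with large
fundamental group, containing smooth connected surfaces $D_i=X\cap E_i$ which are finite over $A$. Since $X$ is cut out
by $\dim V-3$ sections of an ample line bundle, it meets every subvariety of codimension 2 of $V$ in a set of positive
dimension. So for every $z\in C_i\cap C_j$ there is an irreducible curve
$$\Gamma_z\subset D_i\cap D_j$$
whose projection to $Y_0$ is the point $z$.

Property d) follows from Lemma \ref{cut} c), and the first part of c) is Lemma \ref{cut} d). The lifted metric on
$\tilde X$ is complete, and its holomorphic sectional curvature is bounded above by a negative constant. By the
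Ahlfors--Schwarz lemma, for each $\epsilon>0$ the diameter of $f(\overline\Delta)$ is bounded uniformly over all
holomorphic maps $f:\Delta_{1+\epsilon}\to\tilde X$. This gives the discrete disk property.

\textbf{Step 3.} We prove a) and b). Let $\tilde Z$ be a connected component of the inverse image of $Z$ in $\tilde Y_0$.
Each irreducible component of $\tilde Z$ is mapped isomorphically onto some $C_i$, and two different components over the
same $C_i$ are disjoint. These components form a locally finite family, which is infinite by Theorem \ref{string}. Each of
them meets only finitely many others. Since $\tilde Z$ is connected, there is a sequence $C^1,C^2,\dots$ of distinct
components such that $C^j\cap C^{j+1}\neq\emptyset$ for all $j$. Let $C_{i(j)}$ be the image of $C^j$. Using (\ref{fp}) we
define
$$\tilde D^j=\{(x,\tilde w)\in\tilde X:\ x\in D_{i(j)},\ \tilde w\in C^j\times\tilde A\times\{0\}\}.$$
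This is a closed submanifold of $\tilde X$, isomorphic to $D_{i(j)}\times_A\tilde A$. The function $h$, taken on the
$\tilde A$ coordinate, has the same meaning on all the $\tilde D^j$.

Let $\tilde z\in C^j\cap C^{j+1}$ and let $z\in Z$ be its image. A point of $\tilde D^j$ which lies over $\Gamma_z$ has
$\tilde Y_0$ coordinate $\tilde z$, because $\tilde z$ is the only point of $C^j$ over $z$. Such a point therefore belongs
to $\tilde D^{j+1}$. By Lemma \ref{levi} b), every connected component of $\tilde D^j\cap\{h=0\}$ meets
$\tilde D^{j+1}\cap\{h=0\}$. So we can choose inductively connected components $\Lambda^j$ of $\tilde D^j\cap\{h=0\}$ such
that $\Lambda^j\cap\Lambda^{j+1}\neq\emptyset$.

Put $\Sigma=\bigcup_{j\geq 1}\Lambda^j$. This set is connected. The compact set $\Lambda^j$ projects into $C^j$, and the
curves $C^j$ leave every compact subset of $\tilde Y_0$. Hence $\Sigma$ is closed and not compact. By Lemma \ref{levi} a), a
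plurisubharmonic function on $\tilde X$ is constant on each $\Lambda^j$, and therefore on $\Sigma$. This proves a).

By Lemma \ref{levi} a) again, a plurisubharmonic function on a neighborhood of $\Lambda^1$ is constant on a germ of a curve.
So no neighborhood of $\Lambda^1$ carries a strongly plurisubharmonic function. This proves b).
\end{proof}

\begin{teo}\label{homot}
Let $X$ be the threefold constructed in the proof of Theorem \ref{main}. If $X'$ is a compact K\"ahler threefold homotopy
equivalent to $X$, then $\tilde X'$ is not Stein.
\end{teo}

\begin{proof}
\textbf{Step 1.} We record three properties of $X$ which depend only on its homotopy type. Let $H\cong\Z$ be the image of
$\pi_1(A)$ in $\pi_1(X)=\pi_1(Y_0)\times\pi_1(S)\times\pi_1(B)$.
\nn
i) $H^4(\tilde X/H,\C)\neq0$. Indeed $\sigma(D_1)\subset C_1\times A\times\{0\}$ and $C_1$ is simply connected, so $D_1$
lifts to $\tilde X/H$. Its fundamental class is non-zero already in $H_4(X,\C)$.
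\nn
ii) The image of $H$ in $H_1(X,\R)$ is zero. Indeed the image of $H^1(S,\C)\to H^1(A,\C)$ has dimension at most 1, and it has
even dimension by Hodge theory.
\nn
iii) The cup product $\bigwedge^6H^1(X,\R)\to H^6(X,\R)$ is not zero. Indeed $X\to B$ is generically finite, so the pull-back
of the cube of a K\"ahler class of $B$ is not zero.
\nn
We identify $\pi_1(X')$ with $\pi_1(X)$ by a homotopy equivalence. Then i), ii) and iii) hold for $X'$.

\textbf{Step 2.} We show that $\tilde X'/H$ contains an analytic subset $F$ with $\dim F\leq2$ and $H^4(F,\C)\neq0$. Let $\C^g$
be the universal covering of the Albanese torus of $X'$ and let $X'_0$ be the induced covering of $X'$. By iii) the Albanese map
is generically finite. So we get a proper, generically finite holomorphic map $f:X'_0\to\C^g$. By ii) there is a covering map
$\pi:\tilde X'/H\to X'_0$. The sheaf $\mathcal L=\pi_*\C$ is locally constant, and $H^4(X'_0,\mathcal L)\neq0$ by i).

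The sheaves $R^jf_*\mathcal L$ are weakly $\C$-constructible, and the stalk of $R^jf_*\mathcal L$ at $y$ is
$H^j(\pi^{-1}f^{-1}(y),\C)$. The image of $f$ has dimension 3. The points whose fiber has positive dimension form an analytic set
of dimension at most 1. The points whose fiber has dimension 2 form a discrete set. So $R^jf_*\mathcal L$ is supported on an
analytic set of dimension at most $3,1,1,0$ for $j=0,1,2,3$ respectively. Proposition \ref{vanish} gives
$$H^{4-j}(\C^g,R^jf_*\mathcal L)=0\quad\text{for }0\leq j\leq3.$$
The Leray spectral sequence now shows that $R^4f_*\mathcal L\neq0$. We take $F=\pi^{-1}f^{-1}(y)$, where $y$ is a point with
non-zero stalk.

\textbf{Step 3.} Let $\tilde F\subset\tilde X'$ be the inverse image of $F$. It is a closed analytic subset of dimension at most 2,
and $\tilde F\to F$ is a Galois covering with group $\Z$. The Wang sequence of this covering contains
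$$H^3(\tilde F,\C)\longrightarrow H^4(F,\C)\longrightarrow H^4(\tilde F,\C).$$
If $\tilde X'$ were Stein, both outer groups would vanish by Proposition \ref{vanish}. This contradicts Step 2.
\end{proof}

\begin{teo}\label{top}
For every $n\geq3$ there exists an $n$-dimensional projective manifold $X$ with large fundamental group such that
$$H_j(\tilde X,\R)\neq0\quad\text{for } j=\left\lfloor\frac{3(n-1)}2\right\rfloor.$$
If $n\geq5$, then $\tilde X$ is not homotopy equivalent to any $n$-dimensional Stein manifold, and it is not $q$-complete for
$q\leq (n-3)/2$.
\end{teo}

\begin{proof}
\textbf{Step 1.} We construct $X$. Put $d=n-1$ and $k=\lceil d/2\rceil$, so that $k<d$ and $j=2d-k$. Let $B$ be an abelian variety
of dimension $4n$ and $W=S^k\times B$. Let $\sigma:V\to W$ be the blow-up of $A^k\times\{0\}$, whose codimension we denote by $r$.
The exceptional divisor $E$ is a ${\mathbb P}^{r-1}$-bundle over $A^k$. We have
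$$c=\dim V-n=2k+r-n\geq r-1,$$
so Lemma \ref{cut} applies, with $Y$ a point.

Let $L_0$ be an ample line bundle on $W$. Then $L=\sigma^*L_0^t\otimes\mathcal O(-E)$ is ample for large $t$. On $E$ we write
$\eta=c_1(\sigma^*L_0)$ and $\xi=c_1(\mathcal O(-E))$. We denote by $h_1,\dots,h_k$ and $\theta_1,\dots,\theta_k$ the pull-backs of
$h$ and $\theta$ from the $k$ factors. Consider the polynomial
$$I(t)=\int_E\xi\,\theta_1\cdots\theta_k\,(t\eta+\xi)^{k+r-2}.$$
The classes $\theta_i$ and $\eta$ come from $A^k$, which has dimension $2k$, and $\xi$ restricts to the hyperplane class on the fibers
of $E\to A^k$. So $I$ has degree at most $k$, and the coefficient of $t^k$ is
$$\binom{k+r-2}{k}\int_{A^k}\theta_1\cdots\theta_k\,\eta^k>0.$$
We fix $t$ such that $L$ is ample and $I(t)\neq0$. Lemma \ref{cut} gives an $n$-dimensional $X$ with large fundamental group, cut out
by $c$ sections of some $L^m$. It contains the smooth divisor $D=X\cap E$, whose normal bundle $N$ has first Chern class $-\xi_{|D}$.
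If $\omega$ is a form representing $c_1(L)$, then
\begin{equation}\label{nonzero}
\int_Dc_1(N)\,\theta_1\cdots\theta_k\,\omega^{d-k-1}=-m^cI(t)\neq0.
\end{equation}

\textbf{Step 2.} We construct the cycle. The functions $h_1,\dots,h_k$ define a smooth map $D\to\R^k/\Z^k$. Let $M$ be its fiber over
a regular value. It is a compact oriented manifold of dimension $j$, Poincar\'e dual in $D$ to $\pm dh_1\wedge\dots\wedge dh_k$. It
lifts to a level set of $(h_1,\dots,h_k)$ in $D\times_{A^k}\tilde A^k$, which is a submanifold of $\tilde X$ by (\ref{fp}).

Consider the closed $(j-2)$-form
$$\beta=d^ch_1\wedge\dots\wedge d^ch_k\wedge\omega^{d-k-1}$$
on $D$, and let $\gamma\in H^j(X,\R)$ be its image under the Gysin map. The restriction of $\gamma$ to $D$ is $c_1(N)\beta$. Since
$\theta_i=dh_i\wedge d^ch_i$, we get from (\ref{nonzero}) that
$$\int_M\gamma=\pm\int_Ddh_1\wedge\dots\wedge dh_k\wedge c_1(N)\wedge\beta\neq0.$$
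So $M$ is not homologous to zero in $X$, and its lift is not homologous to zero in $\tilde X$.

\textbf{Step 3.} We have $j=n+\lfloor(n-3)/2\rfloor$. If $n\geq5$ then $j>n$, and by Proposition \ref{vanish} an $n$-dimensional Stein
manifold has no real homology in degree $j$. On an $n$-dimensional $q$-complete manifold, coherent cohomology vanishes in degrees
$\geq q$ (see \cite{AG}). By the holomorphic de Rham resolution its cohomology with coefficients in $\C$ vanishes in degrees $\geq n+q$.
So $\tilde X$ is not $q$-complete when $n+q\leq j$.
\end{proof}

\noindent
\textbf{Remarks.} 1) No surface has large fundamental group, a non-Stein universal covering and property d) of Theorem \ref{main}.
This follows from a theorem of Napier (\cite{Nap}, Theorem 6.2): if a non-compact holomorphically convex smooth surface has a
2-dimensional Remmert reduction, then each of its coverings which contains no infinite Nori string is holomorphically convex. Indeed, let
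$X\to B=\C^b/G'$ be generically finite, with $X$ a smooth projective surface. A connected component of $X\times_B\C^b$ satisfies
Napier's hypothesis and is covered by $\tilde X$. So $\tilde X$ is Stein as soon as it contains no compact curve.
\nn
2) The analogue of Theorem \ref{homot} is false for the fourfold of \cite{OA2}. That fourfold is a smooth complete intersection of
hypersurfaces of large degree in a product $S'\times B$, where $B$ is an abelian variety of dimension 6. By Lemma \ref{finite}, a general
complete intersection of the same type is finite over $B$. Its universal covering therefore covers a manifold which is finite over $\C^6$,
and so it is Stein.

\end{document}
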